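\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}

\keywords{Hele--Shaw flow, Muskat problem, elastic interface, Willmore energy, global regularity, splash singularity}
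\subjclass[2020]{35R35, 35Q35, 35B44, 53E40, 76D27}

\begin{document}

\title[Large solutions of the elastic Hele-Shaw flow]{Large-Data Global Regularity and Sharp Energy Thresholds for the Hele-Shaw Flow with an Elastic Interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-phase and two-phase Hele-Shaw flows driven by the bending energy of the interface, for large data and without a graph assumption. In two dimensions we show that self-contact is the only possible finite-time singularity. In the stable regime, every periodic graph with less energy than Euler's rectangular elastica generates a global smooth solution, which converges to a flat line. In three dimensions the problem is energy-critical. In the absence of gravity, we show that every embedded sphere with Willmore energy at most $8\pi$ evolves smoothly for all time and converges to a round sphere. The first threshold is optimal for convergence. The second is optimal for the one-phase problem, which has splash singularities at energies arbitrarily close to $8\pi$.
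\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:Intro}

A viscous fluid in a porous medium or in a Hele-Shaw cell obeys Darcy's law, and its free boundary moves in response to the force acting across it. This paper concerns boundaries that resist bending. Such interfaces model reactive Hele-Shaw flows \cite{HLB}, and the same bending force drives hydroelastic waves \cite{PT}.

The Cauchy theory was begun by Wan and Yang \cite{WY}. For two-dimensional graphs, they proved local well-posedness in $H^s$, $s\ge2$, and global well-posedness for small data in $H^s$, $s>\frac32$. Alonso-Or\'an and Granero-Belinch\'on \cite{AG} derived asymptotic models from a three-dimensional version of the problem and solved them for small data. These works leave open what happens to large solutions, which is the question addressed here.

Let $d\in\{2,3\}$ and $\T=\R/2\pi\mathbb Z$. The fluids fill either $M=\T^{d-1}\times\R$ (the \emph{periodic case}) or $M=\R^d$ (the \emph{closed case}), and $y$ denotes the last coordinate. An \emph{interface} is a smooth, compact, connected, embedded hypersurface $\Sigma\subset M$, which in the periodic case is required to separate $y=-\infty$ from $y=+\infty$. We write $\Omega^-$ for its lower or bounded side, $\Omega^+$ for the other side, and $n$ for the unit normal pointing into $\Omega^+$. The second fundamental form is $A=\nabla n$, and $H=\operatorname{tr}A$. In the periodic case integrals are taken over one period, and $\Sigma$ is lifted to $\R^d$ whenever we consider chords or dilations.

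The velocities $u^\pm\in L^2(\Omega_t^\pm)$ and the pressures $p^\pm$ satisfy
\begin{equation}\label{Darcy}
\mu^\pm u^\pm+\nabla p^\pm=-\rho^\pm g\,\mathbf e_y,\qquad \dv u^\pm=0\qquad\text{in }\Omega_t^\pm .
\end{equation}
If $V$ is the normal velocity of $\Sigma_t$, the boundary conditions are
\begin{equation}\label{BC}
V=u^-\cdot n=u^+\cdot n,\qquad p^--p^+=\sigma\bE\qquad\text{on }\Sigma_t,
\end{equation}
where $\sigma>0$ and
\begin{equation}\label{Elastic}
\bE=-\Delta_\Sigma H-|A|^2H+\tfrac12H^3
\end{equation}
is the first variation of the bending energy $\cB=\frac12\int_\Sigma H^2$. For a curve with curvature $\kappa=-H$ and arclength $s$, this is the force $\kappa_{ss}+\frac12\kappa^3$ of \cite{WY}. For a surface, $\cW=\frac12\cB=\frac14\int_\Sigma H^2$ is the Willmore energy, and surfaces with $\bE=0$ are called Willmore surfaces.

In the \textbf{two-phase} problem $\mu^\pm>0$. In the \textbf{one-phase} problem $\mu^+=\rho^+=p^+=0$, and every term involving $u^+$ is omitted. We set $\gamma=g(\rho^--\rho^+)$. Thus $\gamma\ge0$ in the one-phase problem, while $\gamma$ may have either sign in the two-phase problem.

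\subsection{Formulation of the problem}
With surface tension in place of bending, the local theory is well developed \cite{Chen,ES,Nguyen}. The global regularity theorems known to us are perturbative; see Chen \cite{Chen}, Constantin \& Pugh \cite{CP}, Lazar \cite{Lazar} and, for three-dimensional bubbles, Gancedo, Garc\'ia-Ju\'arez, Haziot, Patel \& Strain \cite{GGHPS}. For the one-phase problem driven by gravity alone, Dong, Gancedo \& Nguyen \cite{DGN} and Alazard \& Koch \cite{AK} obtained large global solutions. They rely on a comparison principle, which \eqref{Darcy}--\eqref{BC} does not have. Castro, C\'ordoba, Fefferman \& Gancedo \cite{CCFG} constructed splash singularities for that gravity-driven problem.

We use a geometric form of the Dirichlet--Neumann formulation of \cite{Nguyen,WY}. The potentials $\phi^\pm=p^\pm+\rho^\pm gy$ are harmonic, $u^\pm=-\nabla\phi^\pm/\mu^\pm$, and
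\[
\phi^--\phi^+=f:=\sigma\bE+\gamma y\qquad\text{on }\Sigma .
\]
Let $G(\Sigma)$ be the symmetric operator defined by
\[
\int_\Sigma f\,G(\Sigma)f=\min\Big\{\sum_\pm\frac1{\mu^\pm}\int_{\Omega^\pm}|\nabla\phi^\pm|^2:\ \phi^--\phi^+=f\text{ on }\Sigma\Big\},
\]
with $\phi^+=0$ in the one-phase case. Then \eqref{Darcy}--\eqref{BC} is the fifth-order nonlocal equation
\begin{equation}\label{Flow}
V=-G(\Sigma_t)(\sigma\bE+\gamma y).
\end{equation}
For all $\psi^\pm$ with $\nabla\psi^\pm\in L^2(\Omega^\pm)$ we have
\begin{equation}\label{Weak}
\sum_\pm\int_{\Omega^\pm}u^\pm\cdot\nabla\psi^\pm=\int_\Sigma V(\psi^--\psi^+),
\end{equation}
again with $\psi^+=0$ in the one-phase case. In particular $\int_\Sigma V=0$, so volume is conserved. The potential energy, the total energy and the dissipation are
\[
\cP=\frac12\int_\Sigma y^2\,n\cdot\mathbf e_y,\qquad \cE=\sigma\cB+\gamma\cP,\qquad \cD=\sum_\pm\mu^\pm\int_{\Omega^\pm}|u^\pm|^2 .
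\]
In the periodic case $\cP\ge0$. An interface is an \emph{equilibrium} if $\cD=0$, that is, if $f$ is constant.

\begin{proposition}\label{t:Local}
Every interface $\Sigma_0$ generates a unique maximal smooth family of interfaces $(\Sigma_t)_{0\le t<T}$ solving \eqref{Flow}, where $0<T\le\infty$. It satisfies
\begin{equation}\label{Energy}
\frac{d\cE}{dt}=-\cD .
\end{equation}
\end{proposition}

Existence and uniqueness are proved in Appendix \ref{s:Local}. Since $\cE'=\int_\Sigma fV$, the identity \eqref{Energy} is \eqref{Weak} with $\psi^\pm=\phi^\pm$. From now on $T$ denotes the maximal time of existence.

\subsection{Main results}
The first theorem describes the singularities of arbitrary solutions. It includes the Rayleigh--Taylor unstable regime $\gamma<0$.

\begin{theorem}\label{t:Sing}
Consider the one-phase or the two-phase problem, in the periodic or the closed case, and suppose that $T<\infty$.

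$(i)$ If $d=2$, the interface runs into itself. More precisely, there are times $t_j\to T$ and points $z_j,z_j'\in\Sigma_{t_j}$ such that $|z_j-z_j'|\to0$, while the distance from $z_j$ to $z_j'$ along $\Sigma_{t_j}$ is bounded below by a positive constant.

$(ii)$ If $d=3$, there are $t_j\to T$, $z_j\in\Sigma_{t_j}$ and $R_j\to0$ such that $(\Sigma_{t_j}-z_j)/R_j$ converges in $C^3_{\rm loc}$ to a smooth, properly embedded Willmore surface $\Gamma$. This surface has no compact component, satisfies $\int_\Gamma|A|^2<\infty$, and is not a single plane.

In both dimensions, a periodic solution which is a graph with uniformly bounded slope on $[0,T)$ must have $T=\infty$.
\end{theorem}

We turn to global existence, first in the periodic two-dimensional setting of \cite{WY}. The tangent angle $\theta$ of an interface is then a periodic function of arclength. We define its oscillation and the chord-arc constant by
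\[
\omega(\Sigma)=\max\theta-\min\theta,\qquad \cC(\Sigma)=\sup_{z\ne z'}\frac{\operatorname{dist}_\Sigma(z,z')}{|z-z'|}.
\]
The graph of any smooth periodic function $\eta$ has $\omega<\pi$, and its energy is
\[
\cE=\frac\sigma2\int_\T\frac{\eta_{xx}^2}{(1+\eta_x^2)^{5/2}}\,dx+\frac\gamma2\int_\T\eta^2\,dx .
\]
Set
\[
c_0=\int_{-\pi/2}^{\pi/2}\sqrt{\cos\theta}\,d\theta=\frac{\sqrt\pi\,\Gamma(3/4)}{\Gamma(5/4)},\qquad \cE_*=\frac{\sigma c_0^2}{\pi}\approx1.828\,\sigma .
\]
\emph{Euler's rectangular elastica} is the $2\pi$-periodic curve with $\kappa^2=(c_0/\pi)^2\cos\theta$ and $\kappa_s=-\frac12(c_0/\pi)^2\sin\theta$. Its tangent angle oscillates between $\pm\frac\pi2$. When $\gamma=0$ it is an equilibrium with energy $\cE_*$.

We say that a solution ends in a \emph{splash} if $T<\infty$ and $\Sigma_t$ converges smoothly, as $t\to T$, to an immersed hypersurface that touches itself.

\begin{theorem}\label{t:Two}
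Consider the one-phase or the two-phase problem in $M=\T\times\R$.

$(i)$ \textbf{Global regularity.} Let $\gamma\ge0$ and $\cE(\Sigma_0)<\cE_*$. If $\Sigma_0$ is a graph, or more generally if $\omega(\Sigma_0)<\pi$, then $T=\infty$ and $\Sigma_t$ converges exponentially fast in $C^2$ to a horizontal line.

$(ii)$ \textbf{Degeneration.} Let $\gamma=0$ and $\cE(\Sigma_0)<\cE_*$. If $\omega(\Sigma_0)\ge\pi$, then $\sup_{t<T}\cC(\Sigma_t)=\infty$. For the one-phase problem, some of these solutions end in a splash.

$(iii)$ \textbf{Sharpness.} Let $\gamma=0$ and $\e>0$. There is a smooth graph with $\cE<\cE_*+\e$ whose solution converges, as $t\to\infty$, to the rectangular elastica.
\end{theorem}

In three dimensions the bending energy is invariant under dilations, so it does not by itself prevent curvature from concentrating. A round sphere has $\cW=4\pi$, and we obtain global regularity up to twice this value.

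\begin{theorem}\label{t:Three}
Let $M=\R^3$ and $\gamma=0$.

$(i)$ \textbf{Global regularity.} Let $\Sigma_0$ be an embedded sphere with $\cW(\Sigma_0)\le8\pi$. Then, for both the one-phase and the two-phase problem, $T=\infty$ and $\Sigma_t$ converges exponentially fast in $C^2$ to a round sphere enclosing the same volume.

$(ii)$ \textbf{Sharpness.} For every $\e>0$ there is an embedded sphere with $\cW<8\pi+\e$ whose one-phase solution ends in a splash.
\end{theorem}

\begin{remark}
i) The data in Theorem \ref{t:Two}$(i)$ include graphs with arbitrarily large slope, as well as overturned curves; see Remark \ref{r:Large}. The statement extends to graphs in $H^2(\T)$. Indeed, the unique local solution of \cite{WY} lies in $C_tH^2\cap L^2_tH^{9/2}$. Its energy is therefore continuous, and Proposition \ref{t:LWP} can be applied at arbitrarily small positive times.

ii) For a one-phase drop $G(\Sigma)y=n\cdot\mathbf e_y/\mu^-$, so gravity only adds a translation at constant speed. Theorem \ref{t:Three} therefore applies to falling drops in a moving frame.

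iii) We do not treat rigid walls or non-periodic unbounded interfaces. We do not prove that $8\pi$ is sharp for the two-phase problem.
\end{remark}

The global results are collected in Table \ref{tab}.
\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Initial interface}&\textbf{Energy}&\textbf{Limit}&\textbf{Example just above}\\ \hline
periodic graph, $d=2$&$\cE<\cE_*$&flat line&convergence to the elastica\\ \hline
sphere, $d=3$&$\cW\le8\pi$&round sphere&splash (one-phase)\\ \hline
\end{tabular}
\caption{Energy thresholds for the one-phase and two-phase problems.}
\label{tab}
\end{table}

Theorem \ref{t:Three}$(i)$ is the Darcy counterpart of the $8\pi$ theorem of Kuwert \& Sch\"atzle \cite{KS} for the Willmore flow, which Rupp \cite{Rupp} extended to the volume-preserving flow. Those proofs use localized integral estimates for the derivatives of the curvature. Such estimates do not carry over directly to \eqref{Flow}, where the velocity at each point depends on the shape of the whole fluid domain. From that theory we use only the classification of stationary limits, due to Kuwert \& Sch\"atzle \cite{KS} and Bryant \cite{Bryant}.

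Our first ingredient is the inequality
\[
\frac{d\cD}{dt}\le C\,(1+R^{-5}+\cD)\,\cD,
\]
where $R$ is the radius of the largest ball that can roll freely on both sides of the interface. It holds for every solution, and $C$ depends only on the physical parameters. The idea of differentiating the dissipation comes from the Mullins--Sekerka and Hele-Shaw problems for graphs; see Chugreeva, Otto \& Westdickenberg \cite{COW}, Otto, Schubert \& Westdickenberg \cite{OSW} and Alazard \& Bresch \cite{AB}. What matters here is that the geometry is arbitrary and enters only through the power of $R$ dictated by scaling.

The second ingredient is a dichotomy. The function $\cD$ is integrable in time by \eqref{Energy}. If $R^{-5}\le C(1+\cD)$, Gronwall's inequality therefore bounds $\cD$, and with it $1/R$. Otherwise there are times at which the interface, viewed at scale $R$, has almost no dissipation and is almost stationary. Global regularity is thus reduced to a Liouville theorem, and no localized parabolic estimate is needed.

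In two dimensions we also use that $\omega$ cannot cross $\pi$ below the energy $\cE_*$, and an identity that excludes curved equilibria with $\omega<\pi$ for all $\gamma\ge0$. The weight $\sqrt{\cos\theta}$ and the constant $c_0$ are familiar from the stationary theory of elastic graphs \cite{DG}. Energy thresholds for local elastic flows of curves were found in \cite{HSW,MMR,MR}. To construct splashes we open up a self-touching domain and use continuous dependence, an idea taken from \cite{CCFG,CS}.

Section \ref{s:Apriori} contains the a priori estimates, and Section \ref{s:Blowup} the proof of Theorem \ref{t:Sing}. The global results are proved in Section \ref{s:Global} and their sharpness in Section \ref{s:Sharp}. Appendix \ref{s:Local} supplies the local theory. Appendix \ref{s:Willmore} states the results on Willmore surfaces that we use.

\section{Reduction and a priori estimates}\label{s:Apriori}

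\subsection{Reduction to unit scale}
The \emph{reach} $R=R(\Sigma)\in(0,\infty]$ of an interface is given by
\begin{equation}\label{Reach}
\frac1R=\sup_{z\ne z'\in\Sigma}\frac{2\,|(z'-z)\cdot n(z)|}{|z'-z|^2};
\end{equation}
see \cite[Section 4]{Federer}. Equivalently, $R$ is the largest radius for which all open balls tangent to $\Sigma$ are disjoint from $\Sigma$. Along a solution, $R$ is bounded below on compact subintervals of $[0,T)$.

We recall the standard consequences of $R\ge1$. The principal curvatures lie in $[-1,1]$, and $(z,\tau)\mapsto z+\tau n(z)$ is a diffeomorphism of $\Sigma\times(-1,1)$ onto its image. Given $z\in\Sigma$, take orthonormal coordinates $(x',x_d)$ centered at $z$ with $n(z)=\mathbf e_d$, and let
\[
Z_z=\{|x'|<\tfrac14,\ |x_d|<\tfrac14\}.
\]
Then $\Omega^-\cap Z_z=\{x_d<h(x')\}\cap Z_z$, where $|h|\le\frac18$ and $\|h\|_{C^2}$ is bounded by a universal constant.

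If $\Sigma_t$ is a solution, then $r^{-1}\Sigma_{t_1+r^5t}$ is a solution with the same $\sigma$ and $\mu^\pm$, and with period $2\pi/r$ in the periodic case. Under this dilation
\begin{equation}\label{Scaling}
\gamma\mapsto r^4\gamma,\qquad R\mapsto r^{-1}R,\qquad V\mapsto r^4V,\qquad \cB\mapsto r^{3-d}\cB,\qquad \cD\mapsto r^{8-d}\cD .
\end{equation}
An interface obtained by such a dilation with $r\le1$ will be called \emph{normalized} if
\[
R\ge1\qquad\text{and}\qquad\cD\le1 .
\]
In this section the constants $c,C>0$ depend only on $\sigma$, $\mu^\pm$ and the original value of $|\gamma|$. In particular, they do not depend on $r$ or on the area of the interface.

\begin{lemma}\label{t:Elliptic}
Let $\Sigma$ be normalized and let $z\in\Sigma$. There is a number $m_z$ with $|m_z|\le C$ such that
\begin{equation}\label{AlmostConst}
\big\|\sigma\bE+\gamma(y-y(z))-m_z\big\|_{L^4(\Sigma\cap Z_z)}\le C\cD^{1/2}.
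\end{equation}
Moreover $\|h\|_{W^{4,4}(\{|x'|<1/8\})}\le C$. In particular, $|A|+|\nabla A|\le C$ on $\Sigma$.
\end{lemma}

\begin{proof}
The sets $\Omega^\pm\cap Z_z$ are uniformly bi-Lipschitz images of a fixed cylinder. Since $d\le3$, traces of $H^1$ functions lie in $L^4$. By Poincar\'e's inequality, there are constants $m^\pm$ with
\[
\|\phi^\pm-m^\pm\|_{L^4(\Sigma\cap Z_z)}\le C\|\nabla\phi^\pm\|_{L^2(\Omega^\pm\cap Z_z)}\le C\cD^{1/2}.
\]
Subtracting gives \eqref{AlmostConst}. As $A$ is bounded, it follows from \eqref{Elastic} that
\[
\|\sigma\Delta_\Sigma H+m_z\|_{L^4(\Sigma\cap Z_z)}\le C.
\]
Let $\chi\ge0$ be a fixed cutoff supported in $Z_z$ and equal to $1$ near $z$. Then $\int\chi\Delta_\Sigma H=\int H\Delta_\Sigma\chi$ is bounded, and hence $|m_z|\le C$. Thus $\Delta_\Sigma H$ is bounded in $L^4(\Sigma\cap Z_z)$.

We now apply interior estimates on successively smaller balls. In the coordinates $x'$, the operator $\Delta_\Sigma$ has Lipschitz leading coefficients and bounded lower-order coefficients. So $H$ is bounded in $W^{2,4}\subset C^{1,1/2}$ by \cite[Theorem 9.11]{GT}. The function $h$ solves the uniformly elliptic mean curvature equation $a^{ij}(\nabla h)\p_{ij}h=-H$. Schauder estimates bound $h$ in $C^{2,1/2}$ and then in $C^{3,1/2}$. Differentiating the equation twice and using the $W^{2,4}$ estimate again bounds $h$ in $W^{4,4}$.
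\end{proof}

\subsection{The evolution of the dissipation}
A dot denotes the time derivative along normal trajectories. Derivatives and norms of $V$ are taken on $\Sigma$, and $\|V\|_{H^2}^2=\int_\Sigma\big(V^2+|\nabla V|^2+|\nabla^2V|^2\big)$.

\begin{lemma}\label{t:Identity}
Every solution satisfies
\begin{equation}\label{DPrime}
\frac{d\cD}{dt}=-2\int_\Sigma V\dot f+\int_\Sigma V\Big[\mu^-\big(|u^-|^2-2V^2\big)-\mu^+\big(|u^+|^2-2V^2\big)\Big].
\end{equation}
\end{lemma}

\begin{proof}
We pull the problem for $\phi^\pm$ back to a fixed domain by diffeomorphisms equal to the identity outside a compact set. This shows that, once an additive constant is fixed, $\phi^\pm$ is smooth in space and time up to the interface and $\nabla\p_t\phi^\pm\in L^2$. The transport formula and \eqref{Weak} give
\[
\frac{d\cD}{dt}=-2\int_\Sigma V(\p_t\phi^--\p_t\phi^+)+\int_\Sigma V\big(\mu^-|u^-|^2-\mu^+|u^+|^2\big).
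\]
Since $\p_n\phi^\pm=-\mu^\pm V$, differentiating $\phi^--\phi^+=f$ along normal trajectories yields
\[
\p_t\phi^--\p_t\phi^+=\dot f+(\mu^--\mu^+)V^2 .
\]
This proves \eqref{DPrime}.
\end{proof}

\begin{lemma}\label{t:Velocity}
On a normalized interface,
\begin{align}
\|V\|_{L^2}&\le C\cD^{2/5}\|V\|_{H^2}^{1/5},\label{Interp}\\
\int_\Sigma|u^\pm|^2&\le2\|V\|_{L^2}^2+C\cD,\label{Rellich}\\
\int_\Sigma V\dot f&\ge c\|V\|_{H^2}^2-C\|V\|_{L^2}\|V\|_{H^2}.\label{Garding}
\end{align}
\end{lemma}

\begin{proof}
For $0<\delta\le\frac12$, define $\psi^-(z-\tau n(z))=(1-\tau/\delta)V(z)$ for $0\le\tau\le\delta$, and $\psi^-=0$ in the rest of $\Omega^-$. By \eqref{Weak} with $\psi^+=0$,
\[
\|V\|_{L^2}^4\le C\cD\,\|\nabla\psi^-\|_{L^2(\Omega^-)}^2\le C\cD\big(\delta\|\nabla V\|_{L^2}^2+\delta^{-1}\|V\|_{L^2}^2\big).
\]
We use $\|\nabla V\|_{L^2}^2\le\|V\|_{L^2}\|\Delta_\Sigma V\|_{L^2}$ and, if $V\not\equiv0$, choose $\delta=\frac12(\|V\|_{L^2}/\|V\|_{H^2})^{1/2}$. The result is $\|V\|_{L^2}^{5/2}\le C\cD\|V\|_{H^2}^{1/2}$, which is \eqref{Interp}.

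Next, extend $n$ to a vector field $Y$ supported within distance $\frac12$ of $\Sigma$, with $|\nabla Y|\le C$. The field $u=u^\pm$ has zero divergence and curl, so it satisfies Rellich's identity
\[
\dv\big(|u|^2Y-2(Y\cdot u)u\big)=|u|^2\dv Y-2\,u\cdot(u\cdot\nabla)Y .
\]
Integration over $\Omega^\pm$ gives \eqref{Rellich}.

Finally, the induced metric has time derivative $2VA$, and
\begin{gather*}
\dot H=-\Delta_\Sigma V-|A|^2V,\qquad (|A|^2)^{\textstyle\cdot}=-2A:\nabla^2V-2V\operatorname{tr}A^3,\\
(\Delta_\Sigma H)^{\textstyle\cdot}=\Delta_\Sigma\dot H-2\dv_\Sigma(VA\nabla H)+\nabla(VH)\cdot\nabla H .
\end{gather*}
After integration by parts,
\begin{align*}
\int_\Sigma V\dot\bE=\int_\Sigma\Big[&(\Delta_\Sigma V)^2+|A|^2V\Delta_\Sigma V-2VA(\nabla V,\nabla H)\\
&-V\nabla(VH)\cdot\nabla H+V\big(\tfrac12H^3-|A|^2H\big)^{\textstyle\cdot}\Big].
\end{align*}
By Lemma \ref{t:Elliptic}, each term after the first contributes at most $C\|V\|_{L^2}\|V\|_{H^2}$ in absolute value. The same holds for the gravity term, since $\dot y=Vn\cdot\mathbf e_y$. Bochner's formula and the bound on $A$ give $\|V\|_{H^2}^2\le C(\|\Delta_\Sigma V\|_{L^2}^2+\|V\|_{L^2}^2)$, and \eqref{Garding} follows.
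\end{proof}

We can now prove the main a priori estimate.

\begin{proposition}\label{t:Key}
Every solution of \eqref{Flow} satisfies
\begin{equation}\label{KeyEst}
\frac{d\cD}{dt}+c\|V\|_{L^\infty}^2\le C\,(1+R^{-5}+\cD)\,\cD .
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that the interface is normalized at the time considered. Since $\dim\Sigma\le2$, Sobolev's inequality in the charts $Z_z$ gives $\|V\|_{L^\infty}\le C\|V\|_{H^2}$. Write $N=\|V\|_{H^2}$. Lemmas \ref{t:Identity} and \ref{t:Velocity} and Young's inequality give
\begin{align*}
\cD'&\le-2cN^2+CN\big(\|V\|_{L^2}+\|V\|_{L^2}^2+\cD\big)\\
&\le-2cN^2+C\big(\cD^{2/5}N^{6/5}+\cD^{4/5}N^{7/5}+\cD N\big)\\
&\le-cN^2+C\big(\cD+\cD^{8/3}+\cD^2\big).
\end{align*}
As $\cD\le1$, we obtain $\cD'+c\|V\|_{L^\infty}^2\le C\cD$.

In general, fix a time $t_1$ and let $r=\min\{1,R(t_1),\cD(t_1)^{-1/(8-d)}\}$. The solution dilated by this constant factor is normalized at the corresponding time. By \eqref{Scaling}, the previous inequality becomes
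\[
\cD'+c\,r^{d-5}\|V\|_{L^\infty}^2\le Cr^{-5}\cD\qquad\text{at }t=t_1.
\]
Now $r^{d-5}\ge1$. Moreover $r^{-5}\le1+R^{-5}+\cD$, because $5/(8-d)\le1$.
\end{proof}

The exponent $5/(8-d)$ equals $1$ when $d=3$. This is where the energy-critical nature of the problem appears.

\section{Blow-up analysis and the structure of singularities}\label{s:Blowup}

We combine Proposition \ref{t:Key} with the following compactness statement.

\begin{lemma}\label{t:Compact}
Let $\Gamma_j$ be normalized interfaces containing the origin, with gravity coefficients $\gamma_j\to\gamma_\infty$. A subsequence converges in $C^3_{\rm loc}$, with multiplicity one, to a properly embedded hypersurface $\Gamma$ of class $W^{4,4}_{\rm loc}$ with reach at least $1$. If $\cD(\Gamma_j)\to0$, then $\Gamma$ is smooth and $\sigma\bE+\gamma_\infty y$ is constant on each component of $\Gamma$.
\end{lemma}

\begin{proof}
Each cylinder $Z_z$ contains a single sheet of $\Gamma_j$. By Lemma \ref{t:Elliptic} these sheets are bounded in $W^{4,4}\subset C^{3,1/2}$. The Arzel\`a--Ascoli theorem and a diagonal argument give the first assertion, together with weak convergence in $W^{4,4}_{\rm loc}$. Hence $\bE$ converges weakly in $L^4_{\rm loc}$. If $\cD(\Gamma_j)\to0$, then \eqref{AlmostConst} shows that $\sigma\bE+\gamma_\infty y$ is locally constant on $\Gamma$. Schauder estimates, applied alternately to $H$ and to $h$, show that $\Gamma$ is smooth.
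\end{proof}

Translations change $f$ only by a constant, so they preserve \eqref{Flow} and $\cD$.

\begin{proposition}\label{t:Dichotomy}
Let $T\le\infty$, and suppose that
\begin{equation}\label{Hyp}
\sup_{t<T}\cB(\Sigma_t)<\infty,\qquad\int_0^T\cD\,dt<\infty .
\end{equation}
Then one of the following holds.

$(a)$ We have $\inf_{t<T}R>0$, $\sup_{t<T}\cD<\infty$ and $\int_0^T\|V\|_{L^\infty}^2\,dt<\infty$.

$(b)$ The conclusion of Theorem \ref{t:Sing}$(i)$ holds if $d=2$, and that of Theorem \ref{t:Sing}$(ii)$ holds if $d=3$.
\end{proposition}

\begin{proof}
Suppose that $\inf_{t<T}R^5(1+\cD)>0$. Then \eqref{KeyEst} gives
\[
\frac d{dt}\log(1+\cD)\le C\cD .
\]
Hence $\cD$ is bounded, and so $R$ is bounded below. Integrating \eqref{KeyEst} completes the proof of $(a)$.

Otherwise there are times $t_j$ such that $R_j=R(t_j)$ satisfies $R_j^5(1+\cD(t_j))\to0$. In particular $R_j\to0$ and $t_j\to T$. By \eqref{Reach} we can choose $z_j\in\Sigma_{t_j}$ so that
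\[
\Gamma_j=(\Sigma_{t_j}-z_j)/R_j
\]
contains a point $\xi_j\ne0$ with
\begin{equation}\label{Nontrivial}
|\xi_j|^2\le4\,|\xi_j\cdot n(z_j)| .
\end{equation}
By \eqref{Scaling}, $\Gamma_j$ has reach $1$, its gravity coefficient tends to zero, and $\cD(\Gamma_j)=R_j^{8-d}\cD(t_j)\to0$. Lemma \ref{t:Compact} gives a smooth limit $\Gamma$ on which $\bE$ is locally constant. Moreover,
\begin{equation}\label{LimitEnergy}
\int_\Gamma H^2\le2\liminf_{j\to\infty}R_j^{3-d}\cB(\Sigma_{t_j}).
\end{equation}

The limit is not a single hyperplane. If it were, $\Gamma_j\cap B_5$ would be a graph converging in $C^2$ to a flat one. Since $|\xi_j|\le4$, this would give $|\xi_j\cdot n(z_j)|=o(|\xi_j|^2)$, contrary to \eqref{Nontrivial}.

The limit has no compact component. Otherwise the connected interface $\Sigma_{t_j}$ would have diameter $O(R_j)$ in $M$. This is impossible, since it encloses a fixed volume or separates the ends of $M$.

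Let $d=3$. The Gauss--Bonnet theorem gives $\int_{\Sigma_t}|A|^2=2\cB-4\pi\chi(\Sigma_0)$, where $\chi(\Sigma_0)$ is the Euler characteristic. Hence $\int_\Gamma|A|^2<\infty$. Suppose that $\bE=m$ on some component, and take unit-scale cutoffs $\zeta_k$ on this component, centered at points tending to infinity. Since $A$ is bounded,
\[
|m|\int_\Gamma\zeta_k=\Big|\int_\Gamma H\big(-\Delta_\Gamma\zeta_k+(\tfrac12H^2-|A|^2)\zeta_k\big)\Big|\le C\|H\|_{L^2(\operatorname{supp}\zeta_k)}\to0 .
\]
Thus $m=0$, and $\Gamma$ is a Willmore surface.

Let $d=2$. By \eqref{LimitEnergy}, $\Gamma$ is a union of disjoint straight lines, and there are at least two of them. Choose $z_j'\in\Sigma_{t_j}$ such that $(z_j'-z_j)/R_j$ converges to a point on a line of $\Gamma$ that misses the origin. Then $|z_j-z_j'|=O(R_j)$. Let $\ell_j$ be the length of a shortest arc of $\Sigma_{t_j}$ from $z_j$ to $z_j'$. On this arc the tangent angle varies by at most $(2\cB\ell_j)^{1/2}$. If $\ell_j\to0$ along a subsequence, then $\ell_j\le2|z_j-z_j'|=O(R_j)$ for large $j$. The rescaled arcs would then subconverge to a path in $\Gamma$ joining two different lines. Hence $\ell_j$ is bounded below.
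\end{proof}

In the next lemma, convergence in $X$ refers to the height functions over the limit, with the space $X$ defined in Appendix \ref{s:Local}.

\begin{lemma}\label{t:Continue}
Assume \eqref{Hyp} and alternative $(a)$, and suppose that the diameter of $\Sigma_t$ in $M$ is bounded. Then $T=\infty$, and there are $t_j\to\infty$ such that translates of $\Sigma_{t_j}$ converge in $X$ to an equilibrium.
\end{lemma}

\begin{proof}
After one fixed dilation, all the $\Sigma_t$ are normalized. Let $t_j\to T$. By Lemma \ref{t:Compact}, translates of $\Sigma_{t_j}$ subconverge in $C^3$ to a compact embedded hypersurface. Choose a smooth interface $S$ over which this limit is a normal graph. For large $j$ the translates are normal graphs over $S$ too. Their height functions are bounded in $H^4(S)$ by Lemma \ref{t:Elliptic}, so they converge in $X$. By Proposition \ref{t:LWP}, the solutions issuing from $\Sigma_{t_j}$ exist for a time independent of $j$. Therefore $T=\infty$.

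By \eqref{Hyp}, we can now choose $t_j\to\infty$ with $\cD(t_j)\to0$. The limit is then a smooth equilibrium by Lemma \ref{t:Compact}, and we may take it as $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Sing}]
Let $T<\infty$. We first verify \eqref{Hyp}. In the closed case, $\cP'=\int_\Sigma yV=\int_{\Omega^-}u^-\cdot\mathbf e_y$. Thus $|\cP'|\le C\cD^{1/2}$, and $\sigma\cB'\le-\frac12\cD+C$ by \eqref{Energy}.

In the periodic case,
\[
\cP=\int_O|y|,\qquad O=(\Omega^-\cap\{y>0\})\cup(\Omega^+\cap\{y<0\}).
\]
If $\gamma\ge0$, then \eqref{Hyp} follows directly from \eqref{Energy}. If $\gamma<0$, there are two phases, and we apply \eqref{Weak} with $\psi^-=\max(y,0)$ and $\psi^+=\max(-y,0)$. This gives $|\cP'|^2\le C\cD|O|\le C\cD(1+\cP)$. Hence
\[
(\sigma\cB+\cP)'=-\cD+(1-\gamma)\cP'\le-\tfrac12\cD+C(1+\cP),
\]
and Gronwall's inequality gives \eqref{Hyp}.

Under alternative $(a)$ we would have $\int_0^T\|V\|_{L^\infty}dt<\infty$. The interface would stay in a compact set, and Lemma \ref{t:Continue} would give $T=\infty$. So $(b)$ holds, which proves $(i)$ and $(ii)$.

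Finally, suppose that the $\Sigma_t$ are graphs with uniformly bounded slope. For $d=2$ this contradicts $(i)$. For $d=3$ it makes $\Gamma$ a smooth entire graph. Then $\Gamma$ is a plane by Lemma \ref{t:Bernstein}, which contradicts $(ii)$.
\end{proof}

\section{Global regularity below the thresholds}\label{s:Global}

\subsection{The two-dimensional problem}
We parametrize an interface in $\T\times\R$ by arclength, with tangent $\tau=(\cos\theta,\sin\theta)$, normal $n=(-\sin\theta,\cos\theta)$ and curvature $\kappa=\theta_s$. Over one period,
\begin{equation}\label{Closing}
\int\cos\theta\,ds=2\pi,\qquad\int\sin\theta\,ds=0,\qquad\int\kappa\,ds=0 .
\end{equation}
Let $\alpha$ be the midpoint of the range of $\theta$, so that $|\theta-\alpha|\le\omega/2$.

\begin{lemma}\label{t:Trap}
If $\omega=\omega(\Sigma)\le\pi$, then
\[
\cB(\Sigma)\ge\frac1\pi\Big(\int_{-\omega/2}^{\omega/2}\sqrt{\cos\vartheta}\,d\vartheta\Big)^2 .
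\]
If $\omega<\pi$, then $\cC(\Sigma)\le1/\cos(\omega/2)$.
\end{lemma}

\begin{proof}
The angle $\theta$ covers its range at least twice in a period. By the Cauchy--Schwarz inequality and \eqref{Closing},
\[
\Big(2\int_{-\omega/2}^{\omega/2}\sqrt{\cos\vartheta}\,d\vartheta\Big)^2\le\Big(\int\sqrt{\cos(\theta-\alpha)}\,|\kappa|\,ds\Big)^2\le2\cB\cdot2\pi\cos\alpha\le4\pi\cB .
\]
For the second claim, project a chord on the direction $(\cos\alpha,\sin\alpha)$.
\end{proof}

\begin{lemma}\label{t:Equilibria}
If $\gamma\ge0$, every equilibrium with $\omega<\pi$ is a horizontal line. If $\gamma=0$, there is no equilibrium with $\omega>\pi$.
\end{lemma}

\begin{proof}
Let $\omega<\pi$. By \eqref{Closing} we may choose the branch of $\theta$ so that its range contains $0$. Then $|\theta|<\pi$. On this range define
\[
q(\theta)=\sqrt{\cos(\theta-\alpha)}>0,\qquad J(\theta)=\int_0^\theta q .
\]
Since $f$ is constant and $y_s=\sin\theta$, two integrations by parts give
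\[
0=\int f_sJ(\theta)\,ds=\sigma\int\big(q\kappa_s^2+q'\kappa^2\kappa_s-\tfrac12q\kappa^4\big)\,ds+\gamma\int J(\theta)\sin\theta\,ds .
\]
The identity $(q^2)''=-q^2$ means that $q''=-\frac12q-(q')^2/q$. Consequently
\[
q\kappa_s^2+q'\kappa^2\kappa_s-\tfrac12q\kappa^4=q^3\big((\kappa/q)_s\big)^2+(q'\kappa^3)_s .
\]
As $J(\theta)\sin\theta\ge0$, we conclude that $\kappa/q$ is constant. By \eqref{Closing}, $\kappa=0$ and $\theta=0$.

Now let $\gamma=0$, so that $\bE=m$ is constant. Invariance of $\cB$ under vertical translations gives $0=\int\bE\cos\theta\,ds=2\pi m$. The vector $\frac12\kappa^2\tau+\kappa_sn$ has derivative $\bE\,n=0$. Hence $\kappa^2=a\cos(\theta-\beta)$ for some constants $a\ge0$ and $\beta$. If $a=0$ the curve is straight. If $a>0$, then $\cos(\theta-\beta)\ge0$ everywhere, so $\omega\le\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Two}$(i)$ and of the first assertion in $(ii)$]
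Since $\gamma\cP\ge0$, the identity \eqref{Energy} implies \eqref{Hyp} and $\sigma\cB(\Sigma_t)\le\cE(\Sigma_0)<\cE_*$. By Lemma \ref{t:Trap}, there is $\omega_0<\pi$ such that the continuous function $\omega(\Sigma_t)$ never takes a value in $(\omega_0,\pi]$.

Whenever $\cC(\Sigma_t)$ is bounded on $[0,T)$, alternative $(b)$ is impossible. The length of a period, which is at most $2\pi\cC$, is then bounded as well. So Lemma \ref{t:Continue} applies. It gives $T=\infty$ and an equilibrium $S$ that is a limit of translates of the $\Sigma_t$.

If $\omega(\Sigma_0)<\pi$, then $\omega(\Sigma_t)\le\omega_0$ for all $t$, and $\cC$ is bounded by Lemma \ref{t:Trap}. The limit $S$ has $\omega\le\omega_0$, so it is a horizontal line by Lemma \ref{t:Equilibria}. Proposition \ref{t:Stable} then gives exponential convergence of the whole solution.

If $\gamma=0$ and $\omega(\Sigma_0)\ge\pi$, then $\omega(\Sigma_t)>\pi$ for all $t$. Suppose that $\cC$ were bounded. The limit $S$ would have $\omega\ge\pi$ and $\sigma\cB<\cE_*$, and therefore $\omega>\pi$ by Lemma \ref{t:Trap}. This contradicts Lemma \ref{t:Equilibria}.
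\end{proof}

\begin{remark}\label{r:Large}
Let $\omega=\pi-\delta$ with $\delta>0$ small, and let $0\le K\le2c_0$. Let the tangent angle rise from $-\omega/2$ to $\omega/2$ and fall back, with $\kappa^2=\cos\theta$, and then stay constant over a length $K\delta$. Rotate and dilate this arc so that its period vector is $(2\pi,0)$. The angle of rotation is $K\delta/(2c_0)+o(\delta)$, and $\sigma\cB\le\cE_*-c\delta^{3/2}+O(\delta^2)<\cE_*$. The choice $K=0$ gives graphs with arbitrarily large slope, and $K=2c_0$ gives overturned curves. After smoothing, these curves satisfy the hypotheses of Theorem \ref{t:Two}$(i)$ for $\gamma=0$ and for small $\gamma>0$.
\end{remark}

\subsection{The three-dimensional problem}

\begin{lemma}\label{t:Round}
Let $M=\R^3$ and $\gamma=0$. Every equilibrium diffeomorphic to a sphere is a round sphere.
\end{lemma}

\begin{proof}
If $\bE=m$, the invariance of $\cB$ under dilations gives $0=\int_\Sigma\bE\;z\cdot n=3m|\Omega^-|$. So $\Sigma$ is a Willmore surface, and Lemma \ref{t:Bryant} applies.
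\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Three}$(i)$]
Here $\cE=2\sigma\cW$, so \eqref{Hyp} holds. We may assume that $\Sigma_0$ is not round. Then $\cD(0)>0$ by Lemma \ref{t:Round}. After shifting the initial time, we have $\cW(\Sigma_t)\le8\pi-2\delta$ for some $\delta>0$ and all $t$.

Suppose that alternative $(b)$ holds. The rescaled spheres $\Gamma_j$ satisfy the same energy bound, and they converge in $C^3_{\rm loc}$ to a noncompact Willmore surface $\Gamma$ which is not a plane. We first arrange for the convergence to be smooth. If $L_j\to\infty$ slowly enough, then in $B_{L_j+2}$ the surface $\Gamma_j$ is the normal graph over $\Gamma$ of a function $v_j$ with
\[
\|v_j\|_{C^2}\big(1+\operatorname{area}(\Gamma\cap B_{L_j+2})\big)\to0 .
\]
Multiply $v_j$ by a cutoff, bounded in $C^2$, that vanishes in $B_{L_j}$ and equals $1$ outside $B_{L_j+1}$. The new surfaces are embedded spheres which converge smoothly to $\Gamma$ on compact sets. Since $A$ and $\nabla A$ are bounded on $\Gamma$, their energy differs from that of $\Gamma_j$ by $o(1)$. For large $j$ they satisfy $\cW\le8\pi-\delta$ and $\int|A|^2=4\cW-8\pi\le24\pi$.

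By Lemma \ref{t:KS}, an inversion maps $\Gamma\cup\{\infty\}$ onto a smooth embedded Willmore sphere. This sphere is round by Lemma \ref{t:Bryant}. Hence $\Gamma$ is a plane, which is a contradiction.

Thus $(a)$ holds, and $R\ge R_0>0$. Each point of $\Sigma_t$ lies on the boundary of a ball of radius $R_0$ contained in $\Omega_t^-$. As $\Sigma_t$ is connected and $|\Omega_t^-|$ is constant, the diameter of $\Sigma_t$ is bounded. By Lemmas \ref{t:Continue} and \ref{t:Round}, $T=\infty$ and translates of $\Sigma_{t_j}$ converge in $X$ to a round sphere. Proposition \ref{t:Stable} completes the proof.
\end{proof}

\section{Sharpness of the thresholds}\label{s:Sharp}

\subsection{Graphs that converge to the elastica}

\begin{proof}[Proof of Theorem \ref{t:Two}$(iii)$]
Let $S$ be the rectangular elastica. In each period its tangent angle $\theta$ equals $\pm\frac\pi2$ at exactly one point $s_\pm$, and $|\theta|<\frac\pi2$ elsewhere. In the notation of Appendix \ref{s:Local}, the curve $\Sigma_w$ has tangent angle $\theta+w_s+O(\|w\|_{C^1}^2)$.

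Let $\Pi$ be the projection in Proposition \ref{t:StableManifold}. Choose a smooth function $\psi_0$ with $\p_s\psi_0(s_\pm)=\mp1$, and with $L^2$ norm so small that $\|\Pi\psi_0\|_{C^1}<1$. Then $\psi=(1-\Pi)\psi_0$ satisfies $\psi_s(s_+)<0<\psi_s(s_-)$. Proposition \ref{t:StableManifold} gives solutions converging to $S$ with $w(0)=\delta\psi+O(\delta^2)$ in $X\subset C^2$. For small $\delta>0$, the tangent angle of $\Sigma_{w(0)}$ lies strictly between $\pm\frac\pi2$, and its energy is less than $\cE_*+\e$. Both properties persist for small $t>0$, when the curve is smooth. We take such a curve as $\Sigma_0$.
\end{proof}

\subsection{Splash singularities}
We consider the one-phase problem with $\gamma=0$. Let $\overline\Omega$ be a closed ball in the closed case, and a closed half-cylinder in the periodic case. A \emph{touching domain} is a smooth immersion $\iota:\overline\Omega\to M$, equal to the identity far down in the periodic case, with two properties. First, $\iota$ is injective except that $\iota(z_1)=\iota(z_2)$ for one pair of boundary points. Second, in suitable orthonormal coordinates centered at $\iota(z_1)$, neighborhoods of $z_1$ and $z_2$ are mapped to
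\[
\{x_d\le h_1(x')\}\quad\text{and}\quad\{x_d\ge h_2(x')\},
\]
where $h_i(0)=0$, $\nabla h_i(0)=0$ and $h_2-h_1\ge c|x'|^2$.

\begin{proposition}\label{t:Splash}
Arbitrarily close in $C^2$ to the boundary of a touching domain, there is an interface whose one-phase solution ends in a splash.
\end{proposition}

\begin{proof}
Attach an outer collar to $\overline\Omega$, extend $\iota$ to an immersion of the resulting manifold $\widehat M$, and pull back the flat metric. The one-phase problem involves only the fluid region. It therefore makes sense in $\widehat M$, where $\p\Omega$ is embedded, and Proposition \ref{t:LWP} holds there with the same proof.

\emph{Step 1. We may assume that $V(z_1)+V(z_2)>0$.}
Take $\psi\in C_c^\infty(\{1<|x'|<2\})$ with $\psi\ge0$ and $\psi\not\equiv0$. Replace $h_1$ by $h_1+\e^{9/2}\psi(x'/\e)$. For small $\e$ the result is again a touching domain, and it converges in $C^4$ to the original one as $\e\to0$.

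For a graph, $\bE$ is affine in the fourth derivatives of $h$. Its principal coefficients depend only on $\nabla h$, and its principal part is $\Delta^2h$ where $\nabla h=0$. Identifying the boundaries by means of $x'$, we find
\[
\bE_\e=\bE_0+\e^{1/2}k_\e(x'/\e),
\]
where $k_\e$ is supported in $\operatorname{supp}\psi$ and converges smoothly to $\Delta^2\psi$. By Schauder estimates, the contribution of $\bE_0$ to $V$ is bounded uniformly in $\e$.

Let $\Phi_\e$ be the harmonic extension of $k_\e(x'/\e)$ to the perturbed domain. It is uniformly bounded by the maximum principle. It vanishes on the boundary near $z_2$, so $\p_n\Phi_\e(z_2)=O(1)$. Near $z_1$, Schauder estimates show that $\Phi_\e(\e\,\cdot)$ converges in $C^1_{\rm loc}$, up to the boundary, to the unique bounded harmonic extension of $\Delta^2\psi$ to $\{x_d<0\}$. Poisson's formula gives, with $c_d>0$,
\[
\lim_{\e\to0}\e\,\p_n\Phi_\e(z_1)=-c_d\int\frac{\Delta^2\psi}{|x'|^d}\,dx'=-15\,d(d+2)\,c_d\int\frac{\psi}{|x'|^{d+4}}\,dx'<0 .
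\]
Since $V=-(\sigma/\mu^-)\,\e^{1/2}\p_n\Phi_\e+O(1)$, we obtain $V(z_1)\ge c\,\e^{-1/2}$ and $V(z_2)=O(1)$. We fix a small $\e$.

\emph{Step 2. Separating the two sheets.}
Take the perturbed boundary as the reference interface $S\subset\widehat M$, and solve with $w(0)=0$. The solution is smooth up to $t=0$, and
\[
\p_t(h_2-h_1)\big|_{x'=0,\,t=0}=-V(z_1)-V(z_2)<0 .
\]
Hence $h_2<h_1$ at $x'=0$ at some small time $t_0>0$.

Now solve with $w(0)=-\delta$, where $\delta>0$ is small, and let $\Omega_t\subset\widehat M$ be the fluid region. The set $\overline{\Omega_0}$ lies in the interior of the touching domain, so $\iota$ is injective on it. By continuous dependence, this solution is smooth on $[0,t_0]$ and still has $h_2<h_1$ at $x'=0$ at time $t_0$. So $\iota$ is not injective on $\overline{\Omega_{t_0}}$.

Injectivity is an open condition in $t$, so there is a first time $T\in(0,t_0]$ at which it fails. For $t<T$, the images $\iota(\p\Omega_t)$ are interfaces solving \eqref{Flow}. At time $T$, two points of $\overline{\Omega_T}$ have the same image. Both lie on the boundary, for otherwise the local diffeomorphism $\iota$ would fail to be injective slightly earlier. The solution therefore ends in a splash.
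\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Three}$(ii)$]
Let $\chi\ge0$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\varrho$ be the distance to the $y$-axis. For large $L$, consider the surface of revolution
\[
C_L=\{\varrho\ge1,\ |y|=h_L(\varrho)\},\qquad h_L(\varrho)=\int_1^\varrho\frac{\chi(s/L)}{\sqrt{s^2-1}}\,ds .
\]
It is a catenoid for $\varrho\le L$ and a pair of horizontal planes for $\varrho\ge2L$. In between, $|H|\le CL^{-2}$. Hence $\cW(C_L)\le CL^{-2}$. Its total Gauss curvature is $\int K=-4\pi$.

Let $U$ be the component of $\R^3\setminus C_L$ that contains the $y$-axis. Invert about the point $(2,0,0)\notin\overline U$. The image of $U$ is bounded. Near the image of $\infty$ it coincides with the images of the half-spaces $\{\pm y>h_L(2L)\}$, which are two externally tangent balls. We thus obtain a touching domain bounded by an immersed sphere.

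Let $A^\circ$ be the trace-free part of $A$. Then $\cW=\frac12\int|A^\circ|^2+\int K$, and the first term is invariant under inversions. The immersed sphere has $\int K=4\pi$, so its energy is $8\pi+\cW(C_L)$. We take $L$ large and apply Proposition \ref{t:Splash}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:Two}$(ii)$]
For $k\in\mathbb Z$ and large $L$, take the circles of radius $\pi$ centered at $(2k\pi,L)$ and the circles of radius $\pi/2$ centered at $((2k+1)\pi,-L)$. Form the periodic curve that passes alternately over the large circles and under the small ones, moving between them along common tangents.

Each circular arc turns by an angle greater than $\pi$, which tends to $\pi$ as $L\to\infty$. Hence $\omega>\pi$ and
\[
\cB\to\tfrac12(1+2)=\tfrac32<c_0^2/\pi .
\]
The only self-contact in a period is at $(\pi,L)$, where two large circles meet. After smoothing the junctions, with an arbitrarily small change of $\cB$, the region below the curve is a touching domain. Proposition \ref{t:Splash} gives a splash with $\omega(\Sigma_0)>\pi$ and $\cE(\Sigma_0)<\cE_*$.
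\end{proof}

\appendix

\section{Local well-posedness and solutions near equilibria}\label{s:Local}

Fix an interface $S$. On a tubular neighborhood we use the coordinates $(z,w)\in S\times(-\delta_0,\delta_0)$, where the point $z+\varrho\,n(z)$ has $w=\int_0^\varrho\det(1+\tau A(z))\,d\tau$. In these coordinates Lebesgue measure is $dS\,dw$. A function $w:S\to(-\delta_0,\delta_0)$ defines a hypersurface $\Sigma_w$, and we call $w$ its height function. Since $V\,d\Sigma=\p_tw\,dS$, equation \eqref{Flow} becomes
\begin{equation}\label{GraphEq}
\p_tw+\cN(w)=0,\qquad\cN(w)=Q(w)f(w).
\end{equation}
Here $f(w)$ is the $L^2(S)$ gradient of $\cE(\Sigma_w)$, and $Q(w)$ is the nonnegative symmetric operator with $\int_Sf\,Q(w)f=\int_{\Sigma_w}f\,G(\Sigma_w)f$. We work in the spaces
\[
X_0=H^{-1/2}(S),\qquad X_1=H^{9/2}(S),\qquad X=(X_0,X_1)_{7/8,8}=B^{31/8}_{2,8}(S).
\]
Note that $H^4\subset X\subset H^{15/4}\subset C^2$, and that the first embedding is compact.

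\begin{proposition}\label{t:LWP}
Let $w_*\in X$ with $|w_*|<\delta_0$. There are $t_0>0$ and a neighborhood of $w_*$ in $X$ such that each initial value in this neighborhood generates a unique solution
\[
w\in W^{1,8}(0,t_0;X_0)\cap L^8(0,t_0;X_1)
\]
of \eqref{GraphEq}. The solution depends continuously on $w(0)$ in $C([0,t_0];X)$. It is smooth for $t>0$, and smooth up to $t=0$ if $w(0)$ is smooth.
\end{proposition}

\begin{proof}
We can write $\cB(\Sigma_w)=\frac12\int_S(Pw+b)^2$. Here $P=P(w)=a^{ij}\nabla_i\nabla_j$ is elliptic, and $a^{ij}$ and $b$ are smooth functions of $(z,w,\nabla w)$. Therefore
\[
f(w)=\sigma P^*Pw+f_0(w),
\]
where $f_0$ is a third-order differential expression that is affine in $\nabla^3w$.

For real $k\ge0$ let $U_k=\{w\in H^{k+7/2}:|w|<\delta_0\}$. Since $\dim S\le2$, the space $H^{k+3/2}$ is an algebra and acts on $H^{k+1/2}$ by multiplication. Thus $f_0:U_k\to H^{k+1/2}$ is smooth.

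Pull the problem for $\phi^\pm$ back to the fixed domains by a diffeomorphism that moves points along the normals of $S$. Its coefficients, like those of $P$, are then smooth functions of $(w,\nabla w)\in H^{k+5/2}\subset C^{k+1}$. By the Lax--Milgram lemma and elliptic regularity, the operators
\begin{equation}\label{Iso}
1+\sigma P^*P:H^{j+9/2}\to H^{j+1/2},\qquad1+Q:H^{j+1/2}\to H^{j-1/2}
\end{equation}
are isomorphisms for $0\le j\le k$, and they depend smoothly on $w\in U_k$. Equation \eqref{GraphEq} takes the form $\p_tw+\cA(w)w=F(w)$, where
\[
\cA(w)=(1+Q)(1+\sigma P^*P),\qquad F(w)=(1+\sigma P^*P)w+Q\big(w-f_0(w)\big).
\]
The map $F:U_k\to H^{k-1/2}$ is smooth.

The bijection $\cA(w):X_1\to X_0$ is symmetric and positive for the scalar product $\langle(1+Q)^{-1}\cdot,\cdot\rangle$ on $X_0$. It is therefore self-adjoint. By interpolation and \eqref{Iso}, the domain of $\cA(w)^{j/5}$ is $H^{j-1/2}$ for $0\le j\le k+5$. So $\cA(w)$ is also positive and self-adjoint on $H^{k-1/2}$, for an equivalent scalar product, with domain $H^{k+9/2}$. In particular it has maximal $L^8$ regularity on this space.

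We apply \cite[Theorem 5.1.1]{PS} with $k=0$. That theorem requires $(\cA,F)$ to be locally Lipschitz from an open subset of $X$ to $\mathcal L(X_1,X_0)\times X_0$, and $\cA(w_*)$ to have maximal $L^8$ regularity. It gives existence, uniqueness and continuous dependence as stated.

Suppose that $w(0)$ is smooth and that $w\in C([0,t_0];U_k)$, which is known for $k=0$. Maximal regularity extends to continuous families of operators \cite{PSc}. Hence the linear problem
\[
\p_tv+\cA(w(t))v=F(w(t)),\qquad v(0)=w(0),
\]
has a solution in $W^{1,8}_tH^{k-1/2}\cap L^8_tH^{k+9/2}\subset C_tH^{k+15/4}$. By uniqueness at the level $k=0$, $v=w$. Thus $w\in C([0,t_0];U_{k+1/4})$. Induction on $k$ and the equation show that $w$ is smooth. For general $w(0)\in X$, apply the same argument to $\zeta(t)w$, with cutoffs $\zeta$ vanishing near $t=0$.
\end{proof}

Taking $S=\Sigma_0$ and $w(0)=0$, and then continuing the solution, proves Proposition \ref{t:Local}.

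Now let $S$ be an equilibrium. The operator $Q(w)$ annihilates constants, so the linearization of \eqref{GraphEq} is
\[
\cA_0=\cN'(0)=Q(0)f'(0).
\]
It is a lower-order perturbation of $\cA(0)$. Hence it has compact resolvent, and $-\cA_0$ generates an analytic semigroup on $X_0$.

\begin{proposition}\label{t:Stable}
Let $S$ be a horizontal line in $\T\times\R$ with $\gamma\ge0$, or a round sphere in $\R^3$ with $\gamma=0$. If $\|w(0)\|_X$ is small, the solution is global and converges exponentially fast in $X$ to a horizontal line or a round sphere, respectively.
\end{proposition}

\begin{proof}
By \cite[Theorem 2.1]{PSZ}, it suffices to check three conditions. The equilibria near $S$ must form a $C^1$ manifold with tangent space $\ker\cA_0$. The eigenvalue $0$ must be semisimple. The remaining spectrum must have positive real part.

For the line, $\cA_0$ is the Fourier multiplier $|k|(\sigma k^4+\gamma)/(\mu^++\mu^-)$. For a sphere of radius $\varrho$, we have $f'(0)=\sigma\Delta_S(\Delta_S+2\varrho^{-2})$, and $\cA_0$ multiplies spherical harmonics of degree $l$ by
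\[
\frac{\sigma}{\varrho^5}\,\frac{(l-1)\,l^2(l+1)^2(l+2)}{\mu^-(l+1)+\mu^+l}.
\]
The kernel consists of the constants in the first case, and of the harmonics of degree at most one in the second. All other eigenvalues are positive. By Lemmas \ref{t:Equilibria} and \ref{t:Round}, the nearby equilibria are the horizontal lines or the round spheres, and these families have the required tangent spaces.
\end{proof}

The last result is a standard construction of a strong stable manifold.

\begin{proposition}\label{t:StableManifold}
Let $S$ be any equilibrium. There is a finite-rank projection $\Pi$, bounded from $X_0$ to $X_1$, with the following property. For $\psi\in(1-\Pi)X$ and small $\delta$, equation \eqref{GraphEq} has a global solution such that $w(0)=\delta\psi+O(\delta^2)$ in $X$, and $w(t)\to0$ in $X$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Choose $\lambda>0$ which is not the real part of an eigenvalue of $\cA_0$. Let $\Pi$ be the spectral projection for the finitely many eigenvalues with real part less than $\lambda$. Set $\mathbb E=W^{1,8}(\R_+;X_0)\cap L^8(\R_+;X_1)$, which embeds in the bounded continuous functions with values in $X$. The map
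\[
w\mapsto\big(\p_tw+\cN(w),\,(1-\Pi)w(0)\big)
\]
is smooth from a neighborhood of $0$ in $e^{-\lambda t}\mathbb E$ to $e^{-\lambda t}L^8(\R_+;X_0)\times(1-\Pi)X$. Its derivative at $0$ is invertible. On the range of $1-\Pi$ this follows from maximal regularity. On the range of $\Pi$ one integrates an ordinary differential equation from $t=\infty$. By the inverse function theorem, $(0,\delta\psi)$ has a preimage $w=\delta e^{-t\cA_0}\psi+O(\delta^2)$.
\end{proof}

\section{Results on Willmore surfaces}\label{s:Willmore}

\begin{lemma}[Bryant \cite{Bryant}]\label{t:Bryant}
An embedded Willmore surface in $\R^3$ that is diffeomorphic to a sphere is a round sphere.
\end{lemma}

\begin{lemma}[{Kuwert--Sch\"atzle \cite[Lemma 5.1]{KS}}]\label{t:KS}
Let $\Gamma_j\subset\R^3$ be closed surfaces with $\cW(\Gamma_j)\le8\pi-\delta$ and $\int_{\Gamma_j}|A|^2\le C$, where $\delta>0$. Suppose that they converge smoothly on compact sets to a smooth noncompact Willmore surface $\Gamma$. Let $z_0\notin\Gamma$ and $I(z)=(z-z_0)/|z-z_0|^2$. Then $I(\Gamma)\cup\{0\}$ is a smooth closed Willmore surface. Its energy and its genus are at most the lower limits of those of $\Gamma_j$.
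\end{lemma}

The inverted surface has energy less than $8\pi$. It is therefore connected and embedded, by the inequality of Li and Yau \cite{LY}.

\begin{lemma}[Chen--Lamm \cite{CL}]\label{t:Bernstein}
A smooth entire graph in $\R^3$ that is a Willmore surface and satisfies $\int|A|^2<\infty$ is a plane.
\end{lemma}

\end{document}
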